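\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}
\newcommand{\e}{\mathrm{e}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\dd}{\mathfrak{d}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\title[Hilbert modular forms and indivisible class numbers]
{New Lower Bounds for Nonzero Coefficients of Hilbert Modular Forms and for Indivisible Class Numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{11F37, 11F41, 11F33, 11R29.}
\keywords{Half-integral weight; Hilbert modular forms; nonvanishing modulo primes; relative class numbers; theta series}

\begin{abstract}
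Let $f$ be a Hilbert modular form of half-integral weight over a totally real field $F$, and let $\ell$ be an odd prime. We prove that $\gg X^{2/3}/\log X$ of the first $X$ Fourier coefficients of $f$ are nonzero modulo $\ell$, unless $f$ is supported modulo $\ell$ on finitely many square classes. Wang recently passed the square-root barrier for the parity of the partition function. Our theorem passes it for holomorphic forms at every odd prime and over every totally real field. As an application, for all but finitely many $\ell$ and for arbitrarily large $X$, there are $\gg X^{2/3}/\log X$ CM extensions of $F$ with discriminant of norm at most $X$ and relative class number prime to $\ell$.
\end{abstract}

\maketitle

\section{Introduction}
Let $F$ be a totally real number field of degree $g$ with ring of integers $\OO$, and let $\OO^+$ be the set of totally positive elements of $\OO$. A Hilbert modular form of half-integral weight over $F$ (see Section~\ref{sec-pre}) has a Fourier expansion
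\begin{align*}
 f(z)=a(0)+\sum_{n\in\OO^+}a(n)q^n.
\end{align*}
The simplest example is the theta series $\theta(z)=\sum_{x\in\OO}q^{x^2}$, of weight $1/2$. Suppose for the moment that the $a(n)$ are integers. For a prime $\ell$, put
\begin{align*}
 N_f(X):=\#\{n\in\OO^+:\Tr n\leq X^{1/g},\ \ell\nmid a(n)\}.
\end{align*}
There are $\asymp X$ elements $n$ in this range, and $N_\theta(X)\asymp\sqrt X$ for odd $\ell$. For forms that are not congruent to unary theta series, one expects $N_f(X)$ to be much larger, probably of order $X$ when $\ell$ is odd (see \cite[Section~1]{BGS} for $F=\mathbb Q$).

The problem has mostly been studied for $F=\mathbb Q$. After work of Ono and Skinner \cite{OS} and Bruinier \cite{Bruinier}, Bruinier and Ono \cite{BO} obtained the bound $\sqrt X/\log X$ for cusp forms that are not supported modulo $\ell$ on finitely many square classes. Bella\"iche, Green, and Soundararajan \cite{BGS} proved that
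\begin{align}\label{eq-BGS}
 N_f(X)\gg\frac{\sqrt X}{\log\log X}
\end{align}
whenever $f$ is nonconstant modulo $\ell$. Their theorem allows poles at the cusps, so it covers the generating function of the partition function $p(n)$.

Wang \cite{Wang} recently went well beyond the square root in one important case. He showed that $p(n)$ takes each parity for $\gg X^{3/4}/(\log X\log\log X)$ integers $n\leq X$. Two special features enter his proof. The weight becomes integral modulo $2$, and the resulting modular function has a pole at the cusp, so that Faber polynomials are available. The first feature is lost for odd $\ell$, and the second is lost for $g\geq2$.

One of the main reasons for studying $N_f(X)$ is that class numbers occur as coefficients in weight $3/2$. For a totally imaginary quadratic extension $K/F$, called a CM extension, write
\begin{align*}
 h^-(K):=h_K/h_F,\qquad D_K:=\Nm(\dd_{K/F}),
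\end{align*}
where $\dd_{K/F}$ is the relative discriminant. For odd $\ell$, heuristics of Cohen--Lenstra type predict that $\ell\nmid h^-(K)$ for a positive proportion of $K$. For $F=\mathbb Q$ and $\ell\geq5$, Kohnen and Ono \cite{KO} proved that
\begin{align}\label{eq-KO}
 \#\{K:D_K\leq X,\ \ell\nmid h^-(K)\}\gg\frac{\sqrt X}{\log X}.
\end{align}
For general $F$, Naito \cite{Naito} found infinitely many such $K$ for each $\ell$ outside an explicit finite set. Takai \cite{Takai} gave a quantitative version for Galois $F$ by restricting Hilbert modular forms to the diagonal, and Ho\`ang \cite{Hoang} has recently obtained results on the valuation of $h^-(K)$. When $g\geq2$ and $\ell\geq5$, we know of no earlier general bound with exponent larger than $1/2$, either for coefficients or for class numbers.

To state our results, fix a valuation $v$ of $\overline{\mathbb Q}$ above $\ell$ with $v(\ell)=1$. Implied constants may depend on everything except $X$, which is assumed large.

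\begin{theorem}\label{thm-main}
Let $F$ be a totally real field of degree $g$, let $\ell$ be an odd prime, and let $\mu\in\mathbb R$. Let $f=\sum a(n)q^n$ be a Hilbert modular form of parallel weight $k/2$ on $\Gamma_1(N)$ with algebraic coefficients, where $k$ is odd and $4\mid N$. If the set
\begin{align*}
 \mathcal N:=\{n\in\OO^+:v(a(n))<\mu\}
\end{align*}
meets infinitely many classes of $F^\times/F^{\times2}$, then
\begin{align}\label{eq-main}
 \#\{n\in\mathcal N:\Tr n\leq X^{1/g}\}\gg\frac{X^{2/3}}{\log X}.
\end{align}
\end{theorem}

For integer coefficients and $\mu=1$, the left side is $N_f(X)$. The form need not be cuspidal or an eigenform, and $\ell$ may divide the level or ramify in $F$. The hypothesis is necessary, because each square class contains only $O(\sqrt X)$ of the indices counted.

\begin{theorem}\label{thm-class}
Let $\ell\geq5$ be a prime that is unramified in $F$. Let $\mathcal K$ be the set of CM extensions $K/F$ with $v(h^-(K))\leq v(\zeta_F(-1))$. Then
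\begin{align}\label{eq-class-sum}
 \sum_{K\in\mathcal K,\ D_K\leq X}\frac1{\sqrt{D_K}}\gg\frac{X^{1/6}}{\log X}.
\end{align}
In particular, if $\ell$ does not divide the numerator of $\zeta_F(-1)$, then
\begin{align}\label{eq-class-limsup}
 \limsup_{X\to\infty}\frac{\#\{K:D_K\leq X,\ \ell\nmid h^-(K)\}}{X^{2/3}/\log X}>0.
\end{align}
\end{theorem}

For comparison, a bound of the shape \eqref{eq-KO} would give only $\log\log X$ in \eqref{eq-class-sum}. Both theorems fall short of the expected positive proportion, and neither says anything new about the parity of $p(n)$. Also, \eqref{eq-main} and \eqref{eq-class-sum} hold for all large $X$, whereas \eqref{eq-class-limsup} concerns a sequence of values of $X$.

The proof has three steps. Let $\pi$ be a suitable totally positive prime element of large norm $P$. We first show that, for a positive proportion of such primes, some element of $\mathcal N$ is divisible by $\pi$ exactly once. We then consider the series
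\begin{align*}
 H_r=\sum_{n\equiv r\ (\mathrm{mod}\ \pi)}a(\pi n)q^{n/\pi}.
\end{align*}
Although $H_r$ selects a residue class of indices modulo $\pi^2$, its level is divisible only once by $\pi$, and the diagonal matrices modulo $\pi$ carry $H_r$ to the series $H_{\alpha^2r}$. The third and main step shows that most of these conjugates have a nonzero term with $\Tr n\ll P^{2/g}$. Each good prime therefore supplies $\gg P$ elements of $\mathcal N$ of norm $O(P^3)$, and we take $P\asymp X^{1/3}$.

For $g\geq2$, the usual Sturm argument is too weak for the third step (see Remark~\ref{rem-Sturm}). We replace it by a dimension count. We construct many products of theta series, each of which vanishes much less at one chosen cusp than at almost all of its conjugates. If $H_r$ vanished to high order at many conjugate cusps, its powers times these products would give more independent modular forms than can exist.

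Several ideas come from earlier work. Counting indices through a large prime divisor is used in \cite{KO} and \cite{Wang}. Our first step adapts the method of Bruinier \cite{Bruinier}, and passing from $r$ to $\alpha^2r$ by the $q$-expansion principle is as in Radu \cite{Radu}. Comparing leading exponents with a Hilbert function is the principle behind Newton--Okounkov bodies \cite{KK}. Over $\mathbb C$, related estimates at the cusps were obtained by Bakker and Tsimerman \cite{BT} using hyperbolic geometry.

Section~\ref{sec-pre} collects the facts we need about Hilbert modular forms. In Section~\ref{sec-main}, we carry out the three steps, prove Theorem~\ref{thm-main}, and then deduce Theorem~\ref{thm-class}.

\section{Preliminaries}\label{sec-pre}
We write $\e(\cdot)$ for the standard additive character of $\mathbb C/\mathbb Z$, and reserve the letter $\pi$ for prime elements of $\OO$. For $\xi\in F$ with conjugates $\xi_1,\dots,\xi_g$ and for $z$ in the product of $g$ upper half planes, let $q^\xi=\e(\xi_1z_1+\cdots+\xi_gz_g)$. Let $\dd$ be the different of $F$, and put
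\begin{align*}
 \Gamma=\Big\{\gamma=\begin{pmatrix}a&b\\c&d\end{pmatrix}\in\mathrm{SL}_2(F):a,d\in\OO,\ b\in\dd^{-1},\ c\in\dd\Big\}.
\end{align*}
For nonzero $m\in\OO$, the subgroup $\Gamma_0(m)$ is defined by $c\in m\dd$. The subgroup $\Gamma_1(m)$ requires in addition that $a\equiv d\equiv1\pmod m$, and $\Gamma(m)$ requires further that $b\in m\dd^{-1}$.

For $\gamma\in\Gamma_0(4)$, let $j(\gamma,z)=\theta(\gamma z)/\theta(z)$. We use two standard transformation laws (see \cite{Shimura87,Shimura93}). The first is
\begin{align}\label{eq-j4}
 j(\gamma,z)^4=\prod_{i=1}^g(c_iz_i+d_i)^2.
\end{align}
For the second, let $\pi\equiv1\pmod4$ be a totally positive prime element. Then $\theta(\pi z)$ has the character of $F(\sqrt\pi)/F$, that is,
\begin{align}\label{eq-theta-pi}
 \theta(\pi\cdot\gamma z)=\Big(\frac d\pi\Big)j(\gamma,z)\theta(\pi z),\qquad\gamma\in\Gamma_0(4\pi).
\end{align}

For an integer $k\geq1$, set $(h|\gamma)(z)=j(\gamma,z)^{-k}h(\gamma z)$. Given a congruence subgroup $\Gamma'\subseteq\Gamma_0(4)$, a modular form of weight $k/2$ on $\Gamma'$ is a holomorphic function fixed by $\Gamma'$ under this action, and holomorphic at the cusps if $g=1$. We denote by $M_{k/2}(\Gamma')$ the $\overline{\mathbb Q}$-space of those with algebraic Fourier coefficients. For such a form $h$, let $v(h)$ be the infimum of the valuations of its coefficients.

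The following is the $q$-expansion principle. Part (2) expresses the geometric irreducibility of Hilbert modular varieties in characteristic $\ell$.

\begin{lemma}\label{lem-qexp}
(Cf.~\cite{Rapoport,DR,DP}.) Let $m$ be a positive integer divisible by $4$, let $h\in M_{k/2}(\Gamma(m))$, and let $\gamma\in\Gamma_0(4)$.\\
(1) The coefficients of $h$ lie in a number field and have bounded denominators, and $h|\gamma\in M_{k/2}(\Gamma(m))$.\\
(2) If $\ell\nmid m$, then $v(h|\gamma)=v(h)$.
\end{lemma}

The references treat integral weight. The general case reduces to the case $4\mid k$ on multiplying by a power of $\theta$, since $\theta|\gamma=\theta$ and both $\theta$ and $1/\theta$ have integral expansions.

By (1), the infimum $v(h)$ is attained when $h\neq0$. Formal series over the residue field of $v$ form an integral domain, because their parts of least trace multiply as Laurent polynomials in $g$ variables. Hence $v(h_1h_2)=v(h_1)+v(h_2)$.

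\begin{lemma}\label{lem-dim}
There is a constant $C_F$, depending only on $F$, such that for every $k\geq1$ and every congruence subgroup $\Gamma'\subseteq\Gamma_0(4)$,
\begin{align*}
 \dim M_{k/2}(\Gamma')\leq C_F\,[\Gamma_0(4):\Gamma']\,k^g.
\end{align*}
\end{lemma}
\begin{proof}
By \cite{BB}, there is a $k_0$ such that the forms of weight $k_0/2$ embed the Baily--Borel compactification $V$ for $\Gamma_0(4)$ in projective space. Let $\delta$ be its degree. After multiplying by a bounded power of $\theta$, we may assume that $k=tk_0$.

The compactification $V'$ for $\Gamma'$ is irreducible, and it is finite over $V$ of degree at most $[\Gamma_0(4):\Gamma']$. Our forms are sections of the pullback $\mathcal L$ of $\mathcal O_V(t)$, which is ample and globally generated. So $\mathcal L$ maps $V'$ onto a nondegenerate variety of dimension $g$ and degree at most $\mathcal L^g$. The degree of a nondegenerate variety exceeds its codimension, whence
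\begin{align*}
 \dim H^0(V',\mathcal L)\leq\mathcal L^g+g\leq[\Gamma_0(4):\Gamma']\,\delta t^g+g.
\end{align*}
This proves the lemma.
\end{proof}

For the rest of the paper, $\ell$ is odd, $4\mid N$, and $\Delta=\Gamma_1(N)$. We call $\pi\in\OO^+$ \emph{admissible} if $\pi\equiv1\pmod N$ and $P=\Nm\pi$ is a rational prime that is sufficiently large in terms of $F$, $N$ and $\ell$. Then $\OO/\pi=\mathbb F_P$, $P\equiv1\pmod4$, and $\pi\nmid\ell\dd$. Let $\chi$ be the quadratic character of $\mathbb F_P$, and let $\psi(n)=\e(\Tr(n/\pi))$, a nontrivial additive character of $\mathbb F_P$.

Put $\Delta(\pi)=\Delta\cap\Gamma(\pi)$. Reduction modulo $\pi$ identifies $\Delta/\Delta(\pi)$ with $S=\mathrm{SL}_2(\mathbb F_P)$, which therefore acts on $M_{k/2}(\Delta(\pi))$. Let $S^+$ and $S^-$ be its upper and lower triangular subgroups, and write
\begin{align*}
 u_b=\begin{pmatrix}1&b\\0&1\end{pmatrix},\qquad
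 t_\alpha=\begin{pmatrix}\alpha&0\\0&\alpha^{-1}\end{pmatrix},\qquad
 w=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.
\end{align*}

\begin{lemma}\label{lem-invariant}
If $\pi$ is admissible, then $v(h|s)=v(h)$ for all $h\in M_{k/2}(\Delta(\pi))$ and $s\in S$.
\end{lemma}
\begin{proof}
If $\ell\nmid N$, this is contained in Lemma~\ref{lem-qexp}. In general, let $\mathcal F_1$ and $\mathcal F_0$ be the fields of quotients of two forms of equal weight on $\Delta(\pi)$ and on $\Gamma_1(4)\cap\Gamma(\pi)$, respectively. Then $v$ defines a valuation of $\mathcal F_1$.

Put $I=[\Gamma_1(4):\Delta]$. An element $h_1/h_2$ of $\mathcal F_1$ is a root of the polynomial $\prod_\gamma\big((h_2|\gamma)T-h_1|\gamma\big)$, where $\gamma$ runs over the at most $I$ cosets of $\Delta(\pi)$ in $\Gamma_1(4)\cap\Gamma(\pi)$. Thus $[\mathcal F_1:\mathcal F_0]\leq I$, and the restriction of $v$ to $\mathcal F_0$ has at most $I$ extensions to $\mathcal F_1$.

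By Lemma~\ref{lem-qexp} with $m=4P$, the group $S$ preserves this restriction, so it permutes the extensions. Now $S$ is generated by elements of prime order $P$, and these act trivially on a set of size at most $I<P$. Hence $S$ preserves $v$ on $\mathcal F_1$. We apply this to $h/\theta^k$.
\end{proof}

Every $h\in M_{k/2}(\Delta(\pi))$ has an expansion $\sum c(n)q^{n/\pi}$ over $n\in\OO^+\cup\{0\}$. For $r\in\mathbb F_P$, define its $r$-th component by
\begin{align}\label{eq-component}
 h_r:=\sum_{n\equiv r\ (\mathrm{mod}\ \pi)}c(n)q^{n/\pi}
 =\frac1P\sum_{b\in\mathbb F_P}\psi(-rb)\,h|u_b\in M_{k/2}(\Delta(\pi)).
\end{align}
On $S^+$ and $S^-$, we regard $\chi$ as a character by evaluating it on a diagonal entry.

\begin{lemma}\label{lem-scale}
Let $\pi$ be admissible, and suppose that $S^+$ acts on $\phi\in M_{k/2}(\Delta(\pi))$ by $\chi^i$. Then $h(z)=\phi(z/\pi)$ belongs to $M_{k/2}(\Delta(\pi))$, and $S^-$ acts on it by $\chi^{i+k}$. Moreover,
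\begin{align}\label{eq-torus}
 h_r|t_\alpha=\chi(\alpha)^{i+k}h_{\alpha^2r},\qquad r\in\mathbb F_P,\ \alpha\in\mathbb F_P^\times.
\end{align}
\end{lemma}
\begin{proof}
Let $\gamma\in\Delta$ reduce to an element of $S^-$, so that $b\in\pi\dd^{-1}$. Then
\begin{align*}
 \gamma'=\begin{pmatrix}a&b/\pi\\\pi c&d\end{pmatrix}\in\Delta\cap\Gamma_0(\pi),
 \qquad(\gamma z)/\pi=\gamma'(z/\pi).
\end{align*}
Applying \eqref{eq-theta-pi} to $\gamma'$ at the point $z/\pi$ gives $j(\gamma',z/\pi)=\chi(d)j(\gamma,z)$. Therefore
\begin{align*}
 h(\gamma z)=\chi(d)^ij(\gamma',z/\pi)^kh(z)=\chi(d)^{i+k}j(\gamma,z)^kh(z).
\end{align*}
This proves the first two assertions. Finally, \eqref{eq-torus} follows from \eqref{eq-component} and the relation $u_bt_\alpha=t_\alpha u_{b/\alpha^2}$.
\end{proof}

\section{Nonzero coefficients and class numbers}\label{sec-main}
We keep the notation $f$, $k$, $\mu$ and $\mathcal N$ of Theorem~\ref{thm-main}. The hypothesis on square classes is assumed only where stated. For admissible $\pi$, put
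\begin{align*}
 G(z)=\sum_na(\pi n)q^n,\qquad H(z)=G(z/\pi)=\sum_na(\pi n)q^{n/\pi}.
\end{align*}
The series $G$ is the $0$-th component of $f(z/\pi)$. Since $k$ is odd, Lemma~\ref{lem-scale} shows that $G\in M_{k/2}(\Delta(\pi))$ and that $S^+$ acts on it by $\chi$. A second application shows that $H\in M_{k/2}(\Delta(\pi))$, that $S^-$ fixes $H$, and that
\begin{align}\label{eq-H-torus}
 H_r|t_\alpha=H_{\alpha^2r}.
\end{align}

\subsection{Primes leading to a nonzero coefficient}
We call an admissible $\pi$ \emph{good} if some element of $\mathcal N$ is divisible by $\pi$ but not by $\pi^2$. This depends only on the ideal $\pi\OO$. It holds exactly when $v(H_r)<\mu$ for some $r\neq0$.

\begin{lemma}\label{lem-bad}
Suppose that $\pi$ is admissible but not good, and that $\ell\nmid P+1$.\\
(1) We have $v\big((P^{k-1}-1)a(0)\big)\geq\mu$.\\
(2) There is a form $\sum b(n)q^n\in M_{k/2}(\Delta)$ such that $v\big(\chi(n)a(n)-b(n)\big)\geq\mu$ for all $n$ prime to $\pi$.
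\end{lemma}
\begin{proof}
We begin by computing the action of $w$. Lift it to a matrix $\gamma\in\Delta$. Then $\pi$ divides the upper left entry, and since $\pi\equiv1\pmod N$,
\begin{align*}
 \gamma'=\begin{pmatrix}a/\pi&b\\c&\pi d\end{pmatrix}\in\Delta,
 \qquad(\gamma z)/\pi=\gamma'(\pi z).
\end{align*}
By \eqref{eq-j4}, the quotient $\kappa=j(\gamma',\pi z)/j(\gamma,z)$ satisfies $\kappa^4=P^2$, so it is constant. For every $\phi\in M_{k/2}(\Delta)$ we obtain
\begin{align}\label{eq-w}
 \phi(z/\pi)|w=\kappa^k\phi(\pi z),\qquad\phi(\pi z)|w=\kappa^{-k}\phi(z/\pi).
\end{align}
The second formula follows from the first, because $w^2=t_{-1}$ and $\chi(-1)=1$.

For $b\neq0$ we have
\begin{align*}
 u_bw=\begin{pmatrix}b&0\\1&b^{-1}\end{pmatrix}u_{-1/b},
 \qquad\text{so}\qquad f(z/\pi)|u_bw=\chi(b)\,f(z/\pi)|u_{-1/b}.
\end{align*}
Let $\tau=\sum_b\chi(b)\psi(b)$, so that $\tau^2=P$. Summing over all $b\in\mathbb F_P$ gives
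\begin{align}\label{eq-Gw}
 P\cdot G|w=\tau\sum_n\chi(n)a(n)q^{n/\pi}+\kappa^kf(\pi z).
\end{align}
This identity also holds for $f=\theta$ and $k=1$, in which case $G=\theta(\pi z)$. Comparing constant terms in that case with \eqref{eq-w} shows that $\kappa^2=P$.

Now write $h_1\equiv h_2$ when $v(h_1-h_2)\geq\mu$. By Lemma~\ref{lem-invariant}, the elements $s\in S$ with $H|s\equiv H$ form a subgroup. It contains $S^-$, and it contains every $u_b$ because $\pi$ is not good. Hence it is all of $S$. As $\ell\nmid P+1$, the form
\begin{align*}
 \phi=\frac1{P+1}\sum_{s\in S^-\backslash S}H|s\in M_{k/2}(\Delta)
\end{align*}
satisfies $\phi\equiv H$, and so $\phi(\pi z)\equiv G$. We apply $w$ to this congruence, use \eqref{eq-w} and \eqref{eq-Gw}, and replace $z$ by $\pi z$. The result is
\begin{align}\label{eq-twist}
 P\kappa^{-k}\phi(z)\equiv\tau\sum_n\chi(n)a(n)q^n+\kappa^kf(\pi^2z).
\end{align}
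The numbers $P$, $\kappa$ and $\tau$ are units at $v$. Thus (2) holds with the form $P\kappa^{-k}\tau^{-1}\phi$. The constant term of $\phi$ is congruent to $a(0)$, so the constant terms in \eqref{eq-twist} give (1).
\end{proof}

\begin{prop}\label{prop-good}
Suppose that $\mathcal N$ meets infinitely many square classes. For all large $Y$, there are $\gg Y/\log Y$ prime ideals of norm in $[Y,2Y]$ that have a good generator.
\end{prop}
\begin{proof}
Let $R$ be the narrow ray class field of $F$ modulo $N\ell$, and let $m=1+\dim M_{k/2}(\Delta)$. Only finitely many square classes of $F$ become trivial in $R$. Hence we can choose $n_1,\dots,n_m\in\mathcal N$ that are independent in $R^\times/R^{\times2}$.

By the choice of $m$, there are algebraic numbers $c_i$, not all zero, such that $\sum_ic_ib(n_i)=0$ for every $\sum b(n)q^n\in M_{k/2}(\Delta)$. After scaling and reordering, $v(c_i)\geq v(c_1)=0$ for all $i$. Changing the first sign in a sum $\sum_i\pm c_ia(n_i)$ alters it by $\pm2c_1a(n_1)$, whose valuation is less than $\mu$. So there are signs $\epsilon_i$ with
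\begin{align}\label{eq-signs}
 v\Big(\sum_{i=1}^m\epsilon_ic_ia(n_i)\Big)<\mu.
\end{align}

By the Chebotarev density theorem, a positive proportion of the primes $\mathfrak p$ of $F$ have degree one, split completely in $R$, and satisfy $(n_i/\mathfrak p)=\epsilon_i$ for all $i$. Apart from finitely many, they have an admissible generator $\pi$ with $P\equiv1\pmod\ell$. If $\pi$ were not good, Lemma~\ref{lem-bad}(2) would contradict \eqref{eq-signs}.
\end{proof}

\subsection{Products of theta series}
Fix an admissible $\pi$, and put
\begin{align*}
 L=P^{1/g},\qquad W=\Big\lfloor\frac L{20\sqrt g}\Big\rfloor.
\end{align*}
Let $h=\sum c(n)q^{n/\pi}$ satisfy $v(h)\geq0$. We define $\ord h$ as the least value of $\Tr n$ for which $c(n)$ is a unit at $v$, with $\ord h=\infty$ if there is none. It is additive on products. We say that $h$ \emph{begins with} $q^{n/\pi}$ if $c(n)=1$ and every other $n'$ with $c(n')\neq0$ has $\Tr n'>\Tr n$.

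Give $\OO$ the Euclidean norm $|x|=(\Tr x^2)^{1/2}$. The inequality between arithmetic and geometric means gives
\begin{align}\label{eq-minimum}
 |x|\geq L\qquad\text{for all nonzero }x\in\pi\OO.
\end{align}
For $u\in\mathbb F_P$, let $\|u\|$ be the least norm of a representative of $u$. For $u\neq0$, put
\begin{align*}
 \vartheta_u=\sum_{x\equiv u\ (\mathrm{mod}\ \pi)}q^{x^2/\pi}.
\end{align*}
Its coefficients are $0$ or $1$, and $2\vartheta_u$ is the $u^2$-th component of $\theta(z/\pi)$. By Lemma~\ref{lem-scale},
\begin{align}\label{eq-vartheta}
 \vartheta_u\in M_{1/2}(\Delta(\pi)),\qquad
 \vartheta_u|t_\alpha=\chi(\alpha)\vartheta_{\alpha u},\qquad
 \ord\vartheta_u=\|u\|^2.
\end{align}
If $x\in\OO$ and $0<|x|<L/2$, then \eqref{eq-minimum} shows that $\pi\nmid x$ and that $\vartheta_x$ begins with $q^{x^2/\pi}$.

\begin{lemma}\label{lem-spread}
If $\alpha\in\mathbb F_P$ satisfies $\|\alpha\|>12\sqrt g$, then
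\begin{align*}
 \sum_{i=1}^W\|i\alpha\|^2\geq\frac{WL^2}{196}.
\end{align*}
\end{lemma}
\begin{proof}
Suppose not. Then the set $\mathcal I$ of $i\in\{1,\dots,W\}$ with $\|i\alpha\|\leq L/7$ has more than $3W/4$ elements. For $1\leq i\leq W/2$, the sets $\mathcal I$ and $\mathcal I+i$ both lie in $[1,3W/2]$, so they meet. Hence $i\alpha$ has a representative $x_i\in\OO$ with $|x_i|\leq2L/7$.

For $2\leq i\leq W/2$, the element $x_i-x_{i-1}-x_1$ lies in $\pi\OO$ and has length at most $6L/7$. It vanishes by \eqref{eq-minimum}. Thus $x_i=ix_1$, and
\begin{align*}
 \|\alpha\|\leq|x_1|\leq\frac{2L}{7\lfloor W/2\rfloor}.
\end{align*}
The right side tends to $80\sqrt g/7<12\sqrt g$ as $P\to\infty$. Since $P$ is large, this is a contradiction.
\end{proof}

\begin{prop}\label{prop-theta}
There is a family $\mathcal T$ of at least $c_FW^gP^2$ forms, where $c_F>0$ depends only on $F$, with the following properties.\\
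(1) Each $\Theta\in\mathcal T$ is a product of at most $(4g+1)W$ of the series $\vartheta_u$.\\
(2) The members of $\mathcal T$ begin with pairwise distinct monomials $q^{n/\pi}$, and these satisfy $\Tr n\leq WL^2/200$.\\
(3) If $\Theta\in\mathcal T$ and $\|\alpha\|>12\sqrt g$, then $\ord(\Theta|t_\alpha)\geq WL^2/196$.
\end{prop}
\begin{proof}
The squares span $F$ over $\mathbb Q$, because $2x=(x+1)^2-x^2-1$. Fix $\omega_1,\dots,\omega_g\in\OO$ whose squares are linearly independent over $\mathbb Q$, and put
\begin{align*}
 \Omega=\sum_{i=1}^g|\omega_i|^2,\qquad Z=\Big\lfloor\frac{L^2}{400\,\Omega}\Big\rfloor.
\end{align*}
Let $y=(y_1,\dots,y_g)\in\{0,1,\dots,WZ\}^g$. Write each $y_i$ as a sum of $W$ integers in $[0,Z]$, and write each of these as a sum of four squares. After discarding zeros, we obtain
\begin{align*}
 \sum_{i=1}^gy_i\omega_i^2=x_1^2+\cdots+x_s^2,\qquad s\leq4gW,
\end{align*}
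where each $x_j$ has the form $t\omega_i$ with $t\in\mathbb Z$ and $0<t^2\leq Z$. In particular, $0<|x_j|\leq L/20$. The integers $1,\dots,W$ also have length at most $L/20$. Define
\begin{align*}
 \Theta_y=\vartheta_1\vartheta_2\cdots\vartheta_W\cdot\vartheta_{x_1}\cdots\vartheta_{x_s}.
\end{align*}
This form satisfies (1), and it begins with $q^{n_y/\pi}$, where
\begin{align*}
 n_y=\sum_{i=1}^Wi^2+\sum_{i=1}^gy_i\omega_i^2,\qquad
 \Tr n_y\leq gW^3+WZ\Omega\leq\frac{WL^2}{200}.
\end{align*}
The $n_y$ are distinct, which proves (2). The first $W$ factors give (3), by \eqref{eq-vartheta} and Lemma~\ref{lem-spread}. Finally, there are $(WZ+1)^g$ choices of $y$, and $Z^g\gg L^{2g}=P^2$.
\end{proof}

\subsection{Vanishing at conjugate cusps}
We can now prove the estimate that replaces Sturm's bound.

\begin{prop}\label{prop-order}
There is a positive integer $A$, depending only on $F$, $N$ and $k$, with the following property. Let $\pi$ be admissible with $P$ large, and let $E\in M_{k/2}(\Delta(\pi))$ satisfy $v(E)=0$. Then
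\begin{align*}
 \ord(E|t_\alpha)\leq AP^{2/g}
\end{align*}
for at least $P/2$ elements $\alpha\in\mathbb F_P^\times$.
\end{prop}
\begin{proof}
Let $A$ be any integer with $1\leq A\leq W$, and let $\mathcal A$ be the set of $\alpha\in\mathbb F_P^\times$ with $\ord(E|t_\alpha)>AL^2$. We will prove that
\begin{align}\label{eq-A-bound}
 |\mathcal A|\leq CP/A,
\end{align}
where $C$ depends only on $F$, $N$ and $k$. The proposition then follows with $A=\lceil4C\rceil$.

The number of $\alpha$ with $\|\alpha\|\leq12\sqrt g$ is bounded in terms of $F$. A greedy selection therefore gives $\mathcal B\subseteq\mathcal A$ with $|\mathcal B|\gg_F|\mathcal A|$ such that
\begin{align}\label{eq-separated}
 \|\alpha/\beta\|>12\sqrt g\qquad\text{for all distinct }\alpha,\beta\in\mathcal B.
\end{align}
Put $m=\lceil W/A\rceil$, so that $W\leq mA\leq2W$, and put $k'=(2k+4g+1)W$. Consider the forms
\begin{align}\label{eq-family}
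 \Phi_{i,\beta,\Theta}=E^{mi}\cdot(\Theta|t_\beta^{-1})\cdot\theta^{s},
 \qquad0\leq i<A,\quad\beta\in\mathcal B,\quad\Theta\in\mathcal T.
\end{align}
Here $s=s(i,\Theta)\geq0$ is chosen so that the weight is $k'/2$, which is possible by Proposition~\ref{prop-theta}(1). We claim that these forms are linearly independent.

Suppose that $\sum c_{i,\beta,\Theta}\Phi_{i,\beta,\Theta}=0$ is a nontrivial relation, scaled so that the least valuation of its coefficients is $0$. Let $i_0$ be the least index $i$ for which some $c_{i,\beta,\Theta}$ is a unit. Choose $\alpha\in\mathcal B$ such that $c_{i_0,\alpha,\Theta}$ is a unit for some $\Theta$. Apply $t_\alpha$ to the relation and pass to the residue field of $v$. By Lemma~\ref{lem-invariant}, all the series involved are integral and the reduction of $E|t_\alpha$ is nonzero. We may therefore cancel $(E|t_\alpha)^{mi_0}$, obtaining
\begin{align}\label{eq-relation}
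 \sum_{i\geq i_0}\ \sum_{\beta,\Theta}c_{i,\beta,\Theta}\,(E|t_\alpha)^{m(i-i_0)}\cdot(\Theta|t_{\alpha/\beta})\cdot\theta^{s}=0
\end{align}
over the residue field.

The terms with $i>i_0$ have order greater than $mAL^2\geq WL^2$, because $\alpha\in\mathcal A$. The terms with $i=i_0$ and $\beta\neq\alpha$ have order at least $WL^2/196$, by \eqref{eq-separated} and Proposition~\ref{prop-theta}(3). What remains is a nontrivial combination of the series $\Theta\theta^s$. Each of them begins with the same monomial as $\Theta$, and these monomials are distinct. Among those that occur, one of least trace cannot cancel. So this combination has order at most $WL^2/200$, which contradicts \eqref{eq-relation}. The claim follows.

The forms \eqref{eq-family} lie in $M_{k'/2}(\Delta(\pi))$, and $[\Delta:\Delta(\pi)]<P^3$. Lemma~\ref{lem-dim} now yields
\begin{align*}
 A\,|\mathcal B|\cdot c_FW^gP^2\leq C_F\,[\Gamma_0(4):\Delta]\,P^3\,(2k+4g+1)^gW^g.
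\end{align*}
This proves \eqref{eq-A-bound}.
\end{proof}

\subsection{Lower bounds on nonzero coefficients}
\begin{proof}[Proof of Theorem~\ref{thm-main}]
Let $Y$ be large, and consider one of the prime ideals in Proposition~\ref{prop-good}. The totally positive units congruent to $1$ modulo $N$ have finite index in $\OO^\times$. By Dirichlet's unit theorem, we may choose the good generator $\pi$ so that all its conjugates are $O(P^{1/g})$.

Take $r\neq0$ with $v(H_r)<\mu$, and let $E$ be a scalar multiple of $H_r$ with $v(E)=0$. We apply Proposition~\ref{prop-order} and \eqref{eq-H-torus}. For at least $P/2$ values of $\alpha$, there is an $n\in\OO^+$ with
\begin{align*}
 n\equiv\alpha^2r\pmod\pi,\qquad\Tr n\leq AP^{2/g},\qquad v(a(\pi n))=v(H_r)<\mu.
\end{align*}
These $\alpha$ give at least $P/4$ different classes $\alpha^2r$. Thus $\mathcal N$ contains at least $Y/4$ multiples $\pi n$ of $\pi$ with
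\begin{align*}
 \Tr(\pi n)\leq C_1Y^{3/g},
\end{align*}
where $C_1$ does not depend on $\pi$ or $Y$.

Given a large $X$, choose $Y$ so that $C_1Y^{3/g}=X^{1/g}$. An element of $\OO^+$ with trace at most $X^{1/g}$ has norm at most $X<Y^4$. It is therefore divisible by at most three of our prime ideals. Summing over these ideals, we conclude that
\begin{align*}
 \#\{n\in\mathcal N:\Tr n\leq X^{1/g}\}\gg Y\cdot\frac Y{\log Y}\gg\frac{X^{2/3}}{\log X}.
\end{align*}
\end{proof}

\begin{rem}\label{rem-Sturm}
The usual way to bound the order of $H_r$ is to multiply its $O(P^2)$ conjugates, taken up to scalars, and apply a Sturm bound at level $N$. This gives $\Tr(n/\pi)\ll P$ for most $\alpha$, while Proposition~\ref{prop-order} gives $\Tr(n/\pi)\ll P^{1/g}$. The final exponent would then be $2/(g+2)$, which does not exceed $1/2$ when $g\geq2$.
\end{rem}

\subsection{Lower bounds on indivisible class numbers}
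\begin{proof}[Proof of Theorem~\ref{thm-class}]
Since $\ell$ is unramified in $F$, adjoining the $\ell$-th roots of unity gives an extension of $F$ of degree $\ell-1>2$. If $g$ is even, let $\mathfrak D=\OO$. If $g$ is odd, let $\mathfrak D$ be a prime ideal with $\Nm\mathfrak D\not\equiv0,1\pmod\ell$. Let $B$ be the totally definite quaternion algebra over $F$ of discriminant $\mathfrak D$. Choose representatives for the right ideal classes of a maximal order of $B$, let $R_i$ be their left orders, and put $w_i=[R_i^\times:\OO^\times]$. Define
\begin{align*}
 f=\sum_na(n)q^n:=\frac1{h_F}\sum_i\frac1{w_i}\sum_{x\in R_i,\ \mathrm{trd}(x)=0}q^{\mathrm{nrd}(x)}.
\end{align*}
The inner sums are theta series of ternary lattices. These lattices are unimodular away from $2\mathfrak D$ and lie in a quadratic space of square determinant. By the transformation law for theta series \cite{Shimura93}, we have $f\in M_{3/2}(\Gamma_1(N))$, where $N$ is a sufficiently high power of $2\Nm\mathfrak D$. In particular, $\ell\nmid N$.

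Eichler's mass formula and his formula for optimal embeddings \cite[Chapters~26 and~30]{Voight} give
\begin{align*}
 a(0)=2^{1-g}|\zeta_F(-1)|\prod_{\mathfrak p\mid\mathfrak D}(\Nm\mathfrak p-1),\qquad
 a(n)=\sum_{\Lambda}\frac{m(\Lambda)\,\#\mathrm{Pic}(\Lambda)}{h_F\,[\Lambda^\times:\OO^\times]}.
\end{align*}
Here $n\in\OO^+$, the sum is over the $\OO$-orders $\Lambda$ of $K=F(\sqrt{-n})$ that contain $\sqrt{-n}$, and the integer $m(\Lambda)$ is the product of the local embedding numbers.

The class number $h_K$ divides $\#\mathrm{Pic}(\Lambda)$. The map $\varepsilon\mapsto\varepsilon/\overline\varepsilon$ embeds $\Lambda^\times/\OO^\times$ in the group of roots of unity of $K$, whose order is prime to $\ell$. Hence
\begin{align}\label{eq-valuations}
 v(a(0))=v(\zeta_F(-1)),\qquad v(a(n))\geq v\big(h^-(F(\sqrt{-n}))\big).
\end{align}
Take $\mu=v(\zeta_F(-1))+1$. By \eqref{eq-valuations}, we have $F(\sqrt{-n})\in\mathcal K$ for every $n\in\mathcal N$.

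We next check the hypothesis of Theorem~\ref{thm-main}. The norm map $(\OO/\ell)^\times\to\mathbb F_\ell^\times$ is onto, and $\ell\nmid N$. Every narrow ray class modulo $N\ell$ contains infinitely many primes of degree one. Hence infinitely many prime ideals have an admissible generator $\pi$ with $P\equiv2\pmod\ell$. For these, $\ell\nmid P^2-1$, so $v((P^2-1)a(0))<\mu$. By Lemma~\ref{lem-bad}(1), they are all good. A square class has odd valuation at only finitely many primes, so $\mathcal N$ meets infinitely many square classes. Thus \eqref{eq-main} holds.

It remains to bound the number of $n$ that give the same field $K=F(\sqrt{-n_0})$, where $n_0\in\OO^+$ and $\Tr n_0\leq X^{1/g}$. Write $n_0\OO=\mathfrak c\mathfrak b^2$ with $\mathfrak c$ squarefree. Then $\dd_{K/F}$ divides $4\mathfrak c$, so
\begin{align*}
 D_K\leq4^g\Nm\mathfrak c\leq4^gX.
\end{align*}
The elements $n$ in question are $n_0x^2$ with $0\neq x\in\mathfrak b^{-1}$. On the lattice $\mathfrak b^{-1}$, the positive definite form $\Tr(n_0x^2)$ has minimum at least $(\Nm\mathfrak c)^{1/g}$. By packing balls, the number of $x$ with $\Tr(n_0x^2)\leq X^{1/g}$ is at most
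\begin{align*}
 \Big(1+2\Big(\frac X{\Nm\mathfrak c}\Big)^{1/(2g)}\Big)^g
 \leq3^g\sqrt{\frac X{\Nm\mathfrak c}}\leq6^g\sqrt{\frac X{D_K}}.
\end{align*}
Together with \eqref{eq-main}, this gives
\begin{align*}
 \frac{X^{2/3}}{\log X}\ll\sqrt X\sum_{K\in\mathcal K,\ D_K\leq4^gX}\frac1{\sqrt{D_K}},
\end{align*}
and \eqref{eq-class-sum} follows on rescaling $X$.

Finally, suppose that the number of $K\in\mathcal K$ with $D_K\leq X$ were $o(X^{2/3}/\log X)$. Partial summation would make the sum in \eqref{eq-class-sum} of size $o(X^{1/6}/\log X)$, which is impossible. If $v(\zeta_F(-1))\leq0$, every $K\in\mathcal K$ has $\ell\nmid h^-(K)$, and we obtain \eqref{eq-class-limsup}.
\end{proof}

\end{document}
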